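# Schwinger's pair-creation formula for slowly varying electromagnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quantised Dirac field in 3+1 dimensions in a slowly varying electromagnetic field. The field has arbitrary strength and depends on all four coordinates. Under a condition on the classical trajectories, which holds for almost every potential, we determine the limiting eigenvalue distribution of the pair-creation operator. This proves Nikishov's formula for the mean number of pairs for every mass. We also prove Schwinger's formula for the vacuum persistence probability, with convergence in $L^1_{\rm loc}$ in the mass.

## 1. Introduction

### The problem

Let $\mathcal A=(V,A)\in C_c^\infty(\mathbb R^{1+3};\mathbb R^4)$ be a function of $z=(s,y)$, supported in $|s|<s_*$. Its field is $F=(E,B)=(-\nabla V-\partial_sA,\operatorname{curl}A)$. We take $\hbar=c=1$ and absorb the charge into $\mathcal A$. The potential $\mathcal A^\varepsilon(t,x)=\varepsilon^{-1}\mathcal A(\varepsilon t,\varepsilon x)$ has the slowly varying field $F(\varepsilon t,\varepsilon x)$.

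Let $S_\varepsilon$ be the evolution from time $-s_*/\varepsilon$ to $s_*/\varepsilon$ of
$$i\partial_t\psi=\big(\alpha\cdot(-i\nabla-A^\varepsilon)+m\beta+V^\varepsilon\big)\psi .$$
With $Q^0_\pm$ the spectral projections of the free Dirac operator, put
$$N_\varepsilon=Q^0_+S_\varepsilon Q^0_-S_\varepsilon^*Q^0_+ .$$
In the second-quantised theory [11], the number $\mathbf n$ of pairs created from the vacuum satisfies $\mathbb E\lambda^{\mathbf n}=\det(1-(1-\lambda)N_\varepsilon)$. So $\mathbb E\mathbf n=\operatorname{Tr}N_\varepsilon$, and the vacuum persists with probability
$$p_\varepsilon(m)=\det(1-N_\varepsilon).$$

Define $a,b\ge0$ by $a^2-b^2=|E|^2-|B|^2$ and $ab=|E\cdot B|$. For constant fields, Heisenberg–Euler and Schwinger [3] found the vacuum decay rate
$$w(F,m)=\frac{ab}{4\pi^2}\sum_{k\ge1}\frac1k\coth\Big(\frac{k\pi b}{a}\Big)e^{-k\pi m^2/a}.$$
Nikishov [4] identified the term $k=1$ as the mean creation rate. The *locally constant field approximation* asserts that these rates may be integrated over spacetime when the field varies slowly. The problem is to derive this from the Dirac equation.

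### Previous results

The approximation is standard in strong-field physics. It has been tested numerically [5] and derived by physical arguments for fields depending on one variable, for example in [6]. The closest mathematical results I know are these.

* Lampart and Lewin [1] proved the analogous local formula for the vacuum energy in a static scalar field. Gravejat, Lewin and Séré [2] proved it for a static, purely magnetic field. No pairs are created in either setting.
* Haro [7] studied Schwinger's formula semiclassically for spinless particles. Pickl and Dürr [8] proved adiabatic pair creation by bound states that cross the spectral gap.
* Fermanian Kammerer [9] proved a Landau–Zener formula for the Dirac equation in the present scaling; see also Colin de Verdière [10]. These results describe solutions near one crossing. They do not give traces or determinants over the Dirac sea.

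To my knowledge, neither formula has been proved for fields depending on all four coordinates.

### New results

A *ray* is a solution, with $p\neq0$, of the massless Lorentz equation
$$\dot y=\pm p/|p|,\qquad \dot p=E+\dot y\times B. \tag{1.1}$$
It *ends at* $z_0=(s_0,y_0)$ if $(y,p)\to(y_0,0)$ as $s\uparrow s_0$. The point $z_0$ is *returning* if some ray ending at $z_0$ also has $p\to0$ at an earlier time. We assume:

**(H)** For almost every $z$ with $E(z)\ne0$, we have $E(z)\cdot B(z)\neq0$ and $z$ is not returning.

The second condition prevents pairs created earlier from interfering with new ones. All rates below are integrated over $\{E\cdot B\ne0\}$. Put $d_0=1$ and $d_n=2$ for $n\ge1$.

**Theorem 1.** Assume (H). For every $m>0$ and every $f\in C^1[0,1]$ with $f(0)=0$,
$$\lim_{\varepsilon\to0}\varepsilon^4\operatorname{Tr}f(N_\varepsilon)=\int\frac{ab}{4\pi^2}\sum_{n\ge0}d_n\,f\big(e^{-\pi(m^2+2nb)/a}\big)\,dz .$$
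In particular,
$$\varepsilon^4\,\mathbb E\mathbf n\to\int\frac{ab}{4\pi^2}\coth\Big(\frac{\pi b}a\Big)e^{-\pi m^2/a}\,dz.$$

**Theorem 2.** Assume (H) and put $\mathcal W(m)=\int w(F(z),m)\,dz$. For every compact interval $I\subset(0,\infty)$,
$$\lim_{\varepsilon\to0}\int_I\big|\varepsilon^4\log p_\varepsilon(m)+\mathcal W(m)\big|\,dm=0 .$$
Moreover, $\limsup\varepsilon^4\log p_\varepsilon(m)\le-\mathcal W(m)$ for every $m>0$.

To state genericity, let $\Omega\subset\mathbb R^4$ be bounded and open. Choose a sequence $\mathcal A_j\in C_c^\infty(\Omega;\mathbb R^4)$ that approximates every element of this space in $C^\infty$, with supports in any prescribed neighbourhood of its support. Choose $r_j>0$ with $\sum r_j\|\mathcal A_j\|_{C^j}<\infty$. Let the $\xi_j$ be independent and uniform on $[-1,1]$.

**Theorem 3.** For every $\mathcal A_*\in C_c^\infty(\Omega;\mathbb R^4)$, the potential $\mathcal A_*+\sum r_j\xi_j\mathcal A_j$ satisfies (H) almost surely. In particular, (H) holds on a dense set of potentials.

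I do not prove the lower bound on $p_\varepsilon(m)$ for each individual mass. Fields with $E\cdot B=0\ne E$ on a set of positive measure are not covered.

### Method

Lampart and Lewin write the vacuum energy as a regularised $\operatorname{Tr}\log$ of a Birman–Schwinger operator away from the real spectrum, and localise this trace semiclassically. We do the same for the real-time vacuum amplitude, using a complex mass.

Two further arguments are needed. A positive commutator estimate in the style of Kato identifies the local state for real masses. Subharmonicity, used as in Herman's lower bound for Lyapunov exponents, controls the eigenvalues of $N_\varepsilon$ close to $1$.

## 2. A normal form

We pass to the temporal gauge $V=0$. Then $A$ has bounded derivatives and compact support in $y$, and is a pure gauge for $s\ge s_*$. Write $\mathfrak h=L^2(\mathbb R^3;\mathbb C^2)\otimes\mathbb C^2$, with Pauli matrices $\sigma_j$ and $\tau_j$ in the two factors. With $P=-i\nabla-A^\varepsilon$ and $X=\sigma\cdot P$,
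$$H(t)=X\tau_1+m\tau_3,\qquad \partial_tP=E,\qquad [P_j,P_k]=i\epsilon_{jkl}B_l,\qquad X^2=P^2-\sigma\cdot B .$$
Put $1_\pm=(1\pm\tau_3)/2$. "Diagonal" means commuting with $\tau_3$.

We treat simultaneously the constant fields $F(z)$, with potential $\frac12B\times x-Et$; for these we put $\varepsilon=0$. Fix $m_*>0$ and let $m$ range over
$$\mathcal S=\{\operatorname{Re}m>m_*,\ |\arg m|<\pi/8\}.$$
The constructions also work on a slightly larger sector, so Cauchy's estimates are available in $\mathcal S$.

### 2.1 Operator classes

Let $\Lambda=(X^2+|m|^2)^{1/2}$ and $\omega=(X^2+m^2)^{1/2}$. Let $H^r$ have the norm $\|\Lambda^ru\|$. These are the magnetic Sobolev spaces with parameter $|m|$. So $P_j:H^r\to H^{r-1}$ is bounded, as is multiplication on $H^r$ by $C_b^\infty$ matrix functions.

Write $S\in\mathcal O^k$ if $S(t)$ and all its iterated derivatives under $\partial_t$, $[P_j,\cdot]$ and $[\langle\varepsilon x\rangle,\cdot]$ map $H^r$ to $H^{r-k}$ for all $r$, uniformly in $t,\varepsilon,z,m$. Write $S\in\mathcal O_c^k$ if $\langle\varepsilon x\rangle^nS\in\mathcal O^k$ for all $n$. By Leibniz's rule, orders add under products and $\mathcal O_c$ is a two-sided $*$-ideal.

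**Lemma 4.**

(a) If $|f^{(j)}(\lambda)|\le C_j(|\lambda|+|m|)^{k-j}$ for all $j$, then $f(X)\in\mathcal O^k$ and $\partial_tf(X)\in\mathcal O_c^{k-1/2}$.

(b) If $S\in\mathcal O_c^k$, then $[\omega^{-1},S]$ and $[\Lambda^{-1},S]$ lie in $\mathcal O_c^{k-3/2}$.

*Proof.* (a) Factoring out an integer power of $X+i|m|$, we may assume $-1\le k<0$. The bound on $f(X)$ itself is the spectral theorem. For its derivatives we use the Helffer–Sjöstrand formula.

A derivative of $(X-\zeta)^{-1}$ is a sum of products of $j+1\ge2$ resolvents, separated by $C_b^\infty$ multiplication operators. Put $\rho=|\zeta|+|m|$. Such a product maps $H^r$ to $H^{r+1/2-k}$ with norm at most $C\rho^{1/2-k}|\operatorname{Im}\zeta|^{-j-1}$. The almost analytic extension satisfies $|\bar\partial\tilde f|\le C\rho^{k-j-2}|\operatorname{Im}\zeta|^{j+1}$, so the integral converges. A time derivative always inserts $\sigma\cdot E\in\mathcal O_c^0$.

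(b) We have $[X^2,S]\in\mathcal O_c^{k+1}$. With $R_\nu=(X^2+m^2+\nu^2)^{-1}$,
$$[\omega^{-1},S]=-\frac2\pi\int_0^\infty R_\nu[X^2,S]R_\nu\,d\nu .$$
By (a), $(\nu+|m|)^{3/4}R_\nu$ is bounded in $\mathcal O^{-5/4}$, which gives the claim. The proof for $\Lambda$ is the same. ∎

**Proposition 5.** There are $W,D,K$, holomorphic in $m$, with $W^{\pm1}\in\mathcal O^0$ and
$$W^{-1}HW-iW^{-1}\partial_tW=D+K,$$
such that:

1. $D=\tau_3\omega+\Gamma$, where $\Gamma\in\mathcal O_c^{-1/2}$ is diagonal.
2. $K\in\mathcal O_c^{-8}$ for $m$ in bounded sets, and $\|\Lambda^{1/2}K\Lambda^{1/2}\|\le C|m|^{1/2}$ on all of $\mathcal S$. Also $K=0$ on time intervals where $E\equiv0$.
3. For real $m$, $W$ is unitary and $D,K$ are self-adjoint. The difference $W1_\pm W^*-\mathbf 1(\pm H>0)$ lies in $\mathcal O^{-1}$ and vanishes on time intervals where $E\equiv0$.
4. For $\operatorname{Im}m\le0$, the bounded operator $\gamma:=-\tau_3\operatorname{Im}D$ satisfies $\gamma\ge c_m\Lambda^{-1}$, where $c_m=c|m||\operatorname{Im}m|$ and $c>0$.

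*Proof.* We iterate the Foldy–Wouthuysen transformation, as in [12]. Start with
$$W=\frac{\omega+m-i\tau_2X}{\sqrt{2\omega(\omega+m)}} .$$
The transformed Hamiltonian is $\tau_3\omega+Z$ with $Z=-iW^{-1}\partial_tW$. Lemma 4(a), applied to $W^{\pm1}$ and $\partial_mW^{\pm1}$, gives $Z\in\mathcal O_c^{-1/2}$ and $\partial_mZ\in\mathcal O_c^{-3/2}$.

Suppose the off-diagonal part $Z_o$ lies in $\mathcal O_c^{-j}$, with $j\ge1/2$. Replace $W$ by $We^S$, where
$$S=-\tfrac14\tau_3(\omega^{-1}Z_o+Z_o\omega^{-1})\in\mathcal O_c^{-j-1}.$$
For real $m$, $S$ is skew-adjoint. The commutator $[\tau_3\omega,S]=\tau_3(\omega S+S\omega)$ is off-diagonal, and by Lemma 4(b) it equals $-Z_o$ modulo $\mathcal O_c^{-j-1/2}$. All other new terms lie in $\mathcal O_c^{-j-1}$.

After finitely many steps we reach $\tau_3\omega+Z_d+Z_o$, with $Z_d$ diagonal and $Z_o\in\mathcal O_c^{-8}$. Cauchy's estimate on the corrections gives $\partial_mZ_d\in\mathcal O_c^{-3/2}$.

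Let $\theta=\theta_0(X/r)$, where $\theta_0$ is smooth, $0\le\theta_0\le1$, and $\theta_0$ is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Put $\Gamma=\theta Z_d\theta$ and $K=Z_o+Z_d-\Gamma$. Since $\Lambda\le C_r|m|$ on the range of $1-\theta$, statements 1–3 follow.

For statement 4, note that
$$-\operatorname{Im}\omega=\frac{\operatorname{Re}m\,|\operatorname{Im}m|}{\operatorname{Re}\omega}\ge\operatorname{Re}m\,|\operatorname{Im}m|\,\Lambda^{-1}.$$
Since $Z_d$ is self-adjoint at the mass $\operatorname{Re}m$,
$$|\langle u,(\operatorname{Im}\Gamma)u\rangle|\le C|\operatorname{Im}m|\,\|\Lambda^{-3/4}\theta u\|^2\le Cr^{-1/2}|\operatorname{Im}m|\,\|\Lambda^{-1/2}u\|^2 .$$
Now fix $r$ large. ∎

From now on, constants may depend on $m$, locally uniformly. Let $U$, $\tilde U=W^{-1}UW$ and $U_0$ be the propagators of $H$, $D+K$ and $D$. The last is obtained from $\tilde U$ by a Dyson series. All three preserve every $H^r$.

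### 2.2 Local frames

The *frame at $z$* is obtained by translating $z/\varepsilon$ to the origin and making the time-independent gauge transformation that puts the potential at $t=0$ in the radial gauge. In this frame the potential converges in $C^\infty_{\rm loc}$ to that of the constant field $F(z)$.

**Lemma 6.** In the frame at $z$, for fixed times and mass, the operators $W^{\pm1}$, $\Lambda^{-1/2}$, $\Lambda^{1/2}K\Lambda^{1/2}$, $U$, $U_0$ and their adjoints converge strongly to those of the field $F(z)$.

*Proof.* Call a family $v_\varepsilon$ good if it converges in $L^2$ and is bounded in every $H^r$. Constant families in $C_c^\infty$ are good.

The multiplication operators above preserve good families and give the expected limits. So do the operators $f(X)$ and the resolvents, because $X$ converges in the strong resolvent sense, $C_c^\infty$ being a common core. The operators $W^{\pm1}$ and $K$ are built from these by sums, products, and absolutely convergent series and integrals. Uniform boundedness then gives strong convergence.

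For $U$, use Duhamel's formula and finite propagation speed. For $U_0$, use the Dyson series. ∎

Fix a real $\chi\in C_c^\infty(\mathbb R^3)$ of $L^2$-norm one and a basis $e_j$ of $\mathbb C^4$ that is orthonormal. Let $g$ denote the vector that equals $\chi(x)e^{ip\cdot x}e_j$ in the frame at $z=(s,y)$. Abbreviate $(2\pi)^{-3}\sum_j\int dp$ by $\int dg$. By Plancherel's theorem, at time $s/\varepsilon$,
$$1=\varepsilon^{-3}\int dy\int dg\,|g\rangle\langle g| . \tag{2.1}$$
Integration by parts gives $\|\langle\varepsilon x\rangle^{-4}g\|_{H^{-7}}\le C\langle y\rangle^{-4}\langle p\rangle^{-7}$. Hence
$$\|Kg\|+\|K^*g\|+\|K^*\Lambda^{1/2}g\|\le C\,\mathbf 1_{|s|<s_*}\langle y\rangle^{-4}\langle p\rangle^{-7}. \tag{2.2}$$
In particular,
$$\int\big(\|K(t)\|_1+\|\Lambda^{1/2}K(t)\|_2^2\big)\,dt\le C\varepsilon^{-4}, \tag{2.3}$$
where $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms.

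## 3. Constant fields

Let $F$ be constant with $E\cdot B\ne0$. Rotate so that $B$ is along the third axis; then $E_3\neq0$.

The operators $k=-i\nabla+\frac12B\times x$ commute with $P(t)$. So
$$\mathfrak h=L^2(\mathbb R,dk_3)\otimes\mathfrak g\otimes\mathfrak f,$$
where $\mathfrak g$ carries $k_1,k_2$, and $\mathfrak f=L^2(\mathbb R)\otimes\mathbb C^4$ carries $P_\perp(0)$ and the spinor index. Moreover,
$$P(t)=(P_\perp(0)+E_\perp t,\ k_3+E_3t).$$

Our operators decompose into fibres acting on $\mathfrak f$, which are given by the same formulas and obey the same bounds. We write $S^\flat$ for the fibre at $k_3=0$. The fibre at $k_3$ is obtained from it by a time shift $k_3/E_3$ and a unitary shift of $P_\perp(0)$.

The Landau degeneracy is $|B|/2\pi$ per unit area. For any integrable or positive family with this covariance, we therefore have
$$\int dg\,\langle g,S(0)g\rangle=\frac{|B|}{4\pi^2}\int\operatorname{Tr}S^\flat(k_3/E_3)\,dk_3=\frac{ab}{4\pi^2}\int\operatorname{Tr}S^\flat(t)\,dt. \tag{3.1}$$
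Let $\tilde\chi=\chi_0(t)\chi(x)$, with $\chi_0\in C_c^\infty(\mathbb R)$ real and of norm one. For a positive covariant operator $Z$ on $L^2(\mathbb R_t;\mathfrak h)$, the same change of variables gives
$$\operatorname{Tr}(\tilde\chi Z\tilde\chi)=\frac{ab}{4\pi^2}\operatorname{Tr}Z^\flat . \tag{3.2}$$
The eigenvalues of $\Lambda^\flat(t)^2$ are $|m|^2+E_3^2t^2+2n|B|$, with multiplicities $2d_n$. Since $\|K^\flat\|_1\le C\operatorname{Tr}(\Lambda^\flat)^{-8}$,
$$ab\int\|K^\flat(t)\|_1\,dt\le C, \tag{3.3}$$
uniformly over the fields $F(z)$.

Let $m$ be real. By (3.3), the strong limits $Q_\pm^{\rm out}$ and $Q^{\rm in}_\pm$ of $U(0,t)W1_\pm W^*U(t,0)$ exist as $t\to+\infty$ and $t\to-\infty$. In each fibre the convergence holds in trace norm. By Proposition 5(3), we may replace $W1_\pm W^*$ by $\mathbf 1(\pm H(t)>0)$ in the strong limits.

**Proposition 7.** The nonzero eigenvalues of $N^\flat_\infty:=(Q^{\rm out}_+Q^{\rm in}_-Q^{\rm out}_+)^\flat$ are $e^{-\pi(m^2+2nb)/a}$, $n\geq0$, with multiplicities $d_n$.

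*Proof.* First let $E=(0,0,a)$ be parallel to $B$. Then $H^\flat=at\alpha_3+M$, where $M=\alpha_\perp\cdot P_\perp+m\beta$ anticommutes with $\alpha_3$. The operator $M^2$ has eigenvalues $\mu_n^2=m^2+2nb$, with multiplicities $2d_n$. So $H^\flat$ is the direct sum over $n$ of $d_n$ copies of $at\sigma_3+\mu_n\sigma_1$. The Landau–Zener transition probability for this matrix is $e^{-\pi\mu_n^2/a}$ [13].

In general there is a primed Lorentz frame in which the fields have this form. Lorentz and gauge transformations identify the two Hilbert spaces of solutions unitarily. We show that they identify the projections $Q$.

In either frame $H(t)-E\cdot x$ is conserved. For $\psi(0)\in C_c^\infty$ and $\nu\in\mathbb R$, Duhamel's formula therefore gives
$$\|(e^{i\nu H(t)/t}-e^{i\nu E\cdot x/t})\psi(t)\|\to0\qquad(|t|\to\infty).$$
By density this holds for all solutions. Thus $H(t)/t$ and $E\cdot x/t$ have the same limiting distributions.

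Let $\psi\in\operatorname{ran}Q'^{\,\rm out}_\pm$. Since $H'^2=(k_3+at')^2+M^2$, with $k_3$ and $M^2$ conserved, $H'/t'\to\pm a$ in distribution. Hence $x_3'/t'\to\pm1$, and finite propagation speed forces $x'/t'\to(0,0,\pm1)$. So $\psi$ concentrates along a null line. In the original frame, write its direction as $(1,v_\pm)$. This is an eigenvector of the Lorentz force matrix with eigenvalue $\pm a$, so $E\cdot v_\pm=\pm a$.

Take the point of this line at time $t$. On the primed time slice through it, $\psi$ is the sum of data supported within distance $o(t)$ of the point and data of norm $o(1)$. By causality and invariance of the norm, the same is true on the unprimed slice through the point. Hence $H(t)/t\to\pm a$, and $\psi\in\operatorname{ran}Q^{\rm out}_\pm$. Both pairs of projections sum to $1$, so they coincide. The argument for $Q^{\rm in}$ is the same.

Finally, the magnetic spacetime translations act on the solution space as a Heisenberg group, which is nondegenerate because $E\cdot B\neq0$. By the Stone–von Neumann theorem, an operator commuting with them has the form $1\otimes S_0$. The unitary equivalence class of $S_0$ does not depend on the frame, and diagonalising $k_3$ shows that $S_0\cong S^\flat$. Apply this to $Q^{\rm out}_+Q^{\rm in}_-Q^{\rm out}_+$. ∎

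**Lemma 8.** Let $m\in\mathcal S$. If $i\partial_t\psi=H^\flat\psi$ and $(\Lambda^\flat)^{-1/2}\psi\in L^2(\mathbb R;\mathfrak f)$, then $\psi=0$.

*Proof.* The operators $P_0=i\partial_t,P_1,P_2,P_3$ form a basis of the linear position and momentum operators on $L^2(\mathbb R^2)$. Let $\mathcal Q^r$ be the harmonic oscillator scale, with norm $\|(1+\sum P_\mu^2)^{r/2}u\|$. By interpolation and duality, $\psi\in\mathcal Q^{-1/2}$.

This scale is invariant under metaplectic transformations. We may therefore pass to the parallel frame and represent $P_0'+P_3'=\xi$ and $P_0'-P_3'=2ia\partial_\xi$, with $M$ acting in the second variable.

Project onto an eigenspace of $M^2$, with eigenvalue $\mu_n^2\ne0$. Let $\psi_1,\psi_2\in\mathcal Q^{-1/2}(\mathbb R)$ be the components with $\alpha_3=1$ and $\alpha_3=-1$. Then
$$2ia\,\psi_1'=M\psi_2,\qquad \xi\psi_2=M\psi_1 .$$
So $\psi_1$ is homogeneous of degree $\zeta=\mu_n^2/(2ia)$, and the Fourier transform of $\psi_2$ is homogeneous of degree $-\zeta$. One of these degrees has nonnegative real part.

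A nonzero homogeneous distribution of such a degree is a multiple of a power on each half-line, and does not lie in $\mathcal Q^{-1/2}$. To see this, test it against $\sum_{j=1}^J2^{-j}e^{i\theta_j}\varphi(2^{-j}\xi)$, with suitable phases and a suitable $\varphi$ supported in $1<|\xi|<2$. The pairing is at least $cJ$, while the $\mathcal Q^{1/2}$-norm of the test function is $O(\sqrt J)$.

Thus one component vanishes. Since $M$ is invertible, so does the other. ∎

## 4. Proof of Theorem 1

In this section $m$ is real. In the original coordinates, put
$$\Pi(t)=\tilde U(t,-s_*/\varepsilon)\,1_-\,\tilde U(-s_*/\varepsilon,t).$$

**Proposition 9.** Suppose that $E\cdot B\ne0$ at $z_0=(s_0,y_0)$ and that $z_0$ is not returning. In the frame at $z_0$, at time $0$, the projection $W\Pi W^*$ converges strongly to the projection $Q_-^{\rm in}$ of the field $F(z_0)$.

*Proof.* Projections that converge weakly to a projection converge strongly. So fix a unit vector $\psi_0\in C_c^\infty$ and put
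$$\psi(t)=U(t,0)\psi_0,\qquad q_\varepsilon(t)=\|1_-W^*\psi(t)\|^2 .$$
Let $q_F$ be the same quantity for the constant field. With $t_{\rm in}=-(s_*+s_0)/\varepsilon$, we must prove that $q_\varepsilon(t_{\rm in})\to q_F(-\infty)$. We write $\langle\cdot\rangle_t$ for the expectation in $\psi(t)$.

*Step 1: an escape estimate.* Put $n=B(z_0)/(E\cdot B)(z_0)$ and $Y=n\cdot P$. Since $1+Y^2\le C\Lambda^2$,
$$|\dot q_\varepsilon|\le C\|\Lambda^{-1}\psi\|^2\le C\langle(1+Y^2)^{-1}\rangle_t . \tag{4.1}$$

The Heisenberg derivative of $Y$ is the matrix function $J=n\cdot(E+\alpha\times B)$, which equals $1$ at $z_0$. By finite propagation speed, there is $\delta_0>0$ with the following property. For small $\varepsilon$ and $-\delta_0/\varepsilon\le t\le0$, we have $J\psi=\tilde J\psi$, where $\tilde J\ge\frac12$ is a $C_b^\infty$ function of $(\varepsilon t,\varepsilon x)$. The commutators of $Y$ with $J$ and $\tilde J$ are $O(\varepsilon)$.

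It follows that the Heisenberg derivative of $e^{i\nu Y}$ is $i\nu e^{i\nu Y}J+O(\varepsilon\nu^2)$, and that $[e^{i\nu Y},\tilde J]=O(\varepsilon|\nu|)$. If $\phi$ is bounded and $\phi'=\vartheta^2$, Fourier inversion gives
$$\frac d{dt}\langle\phi(Y)\rangle_t\ge\frac12\langle\phi'(Y)\rangle_t-C\varepsilon\Big(\|\widehat{\phi''}\|_{L^1}+\|\vartheta\|_\infty\|\widehat{\vartheta'}\|_{L^1}\Big). \tag{4.2}$$

Take $\phi=\frac\pi2+\arctan$ and $0<\delta<\min(\delta_0,s_0+s_*)$. Integrating (4.1) and (4.2) gives
$$|q_\varepsilon(-\delta/\varepsilon)-q_\varepsilon(-L)|\le C\langle\phi(Y)\rangle_{-L}+C\delta .$$
Let $\varepsilon\to0$, using Lemma 6. In the constant field $J=1$, so the expectation on the right tends to $\langle\psi_0,\phi(Y(0)-L)\psi_0\rangle$. This vanishes as $L\to\infty$. Therefore
$$\limsup_{\varepsilon\to0}|q_\varepsilon(-\delta/\varepsilon)-q_F(-\infty)|\le C\delta . \tag{4.3}$$

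Next take $\vartheta\in C_c^\infty(0,\infty)$ and $\phi(0)=0$. Applying (4.2) to the rescaled and translated function gives
$$\frac d{dt}\langle\phi(\varepsilon Y-\varepsilon t/2)\rangle_t\ge-C\varepsilon^3 .$$
This nonnegative expectation tends to zero at $t=0$. Hence
$$\langle\phi(\varepsilon Y-\varepsilon t/2)\rangle_t\to0\quad\text{uniformly for }-\delta_0/\varepsilon\le t\le0. \tag{4.4}$$
The Heisenberg derivative of $P$ is bounded, so we also have
$$\|P\psi(t)\|\le C(1+|t|). \tag{4.5}$$

*Step 2: macroscopic propagation.* In the variables $(s,y)$, with $h=\varepsilon^2$, the equation is
$$ih\partial_s\psi=\big(\alpha\cdot(-ih\nabla-A)+\varepsilon m\beta\big)\psi .$$
Let $p$ be the symbol of $\varepsilon P$. Let $\lambda_\pm=\pm(p^2+\varepsilon^2m^2)^{1/2}$ and $\Pi_\pm$ be the eigenvalues and eigenprojections of $\alpha\cdot p+\varepsilon m\beta$.

We use the standard propagation of Wigner measures [14], in the following form. For a scalar symbol $\varphi$ compactly supported in $\{p\ne0\}$, one can add an off-diagonal $O(h)$ term to $\varphi\Pi_\pm$ so that the Heisenberg derivative of its quantisation is
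$$\operatorname{Op}_h\big((\partial_s\varphi+\{\lambda_\pm,\varphi\})\Pi_\pm\big)+O(h).$$
This is uniform in the parameter $\varepsilon m$, because the gap stays open on $\operatorname{supp}\varphi$. Every sequence $\varepsilon\to0$ therefore has a subsequence along which the Wigner measure on $\{p\ne0\}$ is $\mu_s^++\mu_s^-$ for every $s$. The two parts are transported by the two flows (1.1) wherever these are defined.

Let $s_0-\delta\le s<s_0$. By (4.4), (4.5) and finite propagation speed, $\mu_s=\mu_s^++\mu_s^-$ has mass one, and
$$\operatorname{supp}\mu_s\subset\{n\cdot p\le(s-s_0)/2,\ |y-y_0|\le s_0-s\},\qquad\int|p|^2d\mu_s\le C(s_0-s)^2 .$$
Rays in the support of $\mu^\pm_{s_0-\delta}$ thus keep $p\ne0$ until time $s_0$. By Fatou's lemma and the boundedness of $\dot p$, almost all of them end at $z_0$.

Since $z_0$ is not returning, these rays extend back to time $-s_*$. The mass of $\mu^\pm_{-s_*}$ is therefore at least that of $\mu^\pm_{s_0-\delta}$. The total mass is at most one, so equality holds for both signs.

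At these two times no mass lies at $p=0$ or at infinity. Proposition 5(3) and the semiclassical functional calculus show that $q_\varepsilon$ tends to the mass of $\mu^-$ at both times. Hence $q_\varepsilon(t_{\rm in})-q_\varepsilon(-\delta/\varepsilon)\to0$. Combine this with (4.3) and let $\delta\to0$. ∎

*Proof of Theorem 1.* The operator $N(t)=1_+\Pi(t)1_+$ vanishes at the initial time and is unitarily equivalent to $N_\varepsilon$ at the final time. In the interaction picture of $D$, its derivative is $-i1_+[K,\Pi]1_+$. By (2.3), $\operatorname{Tr}N_\varepsilon\le C\varepsilon^{-4}$.

Both sides of the asserted limit are thus bounded by $C\|f'\|_\infty$, and we may assume that $f$ is a polynomial. Then
$$\frac d{dt}\operatorname{Tr}f(N)=2\operatorname{Im}\operatorname{Tr}\big(K\Pi1_+f'(N)1_+\big).$$
By (2.1),
$$\varepsilon^4\operatorname{Tr}f(N_\varepsilon)=\int dz\int dg\ 2\operatorname{Im}\langle K^*g,\Pi1_+f'(N)1_+g\rangle .$$

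The bound (2.2) allows dominated convergence. Where $E(z)=0$, the limit of $K^*g$ is zero. At almost every other point, Lemma 6 and Proposition 9 apply. By (3.1), the inner integral then tends to
$$\frac{ab}{4\pi^2}\int\frac d{dt}\operatorname{Tr}f(N^\flat(t))\,dt=\frac{ab}{4\pi^2}\operatorname{Tr}f(N_\infty^\flat).$$
Proposition 7 finishes the proof. ∎

Since $\log(1-\lambda)\le-\sum_{k\le n}\lambda^k/k$ on $[0,1]$, Theorem 1 and monotone convergence give
$$\limsup_{\varepsilon\to0}\varepsilon^4\log p_\varepsilon(m)\le-\mathcal W(m)\qquad(m>0). \tag{4.6}$$

## 5. Proof of Theorem 2

### 5.1 The vacuum amplitude at complex mass

Let $m\in\mathcal S$ with $\operatorname{Im}m\le0$. The following definitions apply both to the slowly varying field and to the fibre of a constant field.

The Feynman kernel is
$$G(t,t')=U_0(t,t')\big(\mathbf 1_{t>t'}-1_-\big).$$
Since $\gamma\ge0$, we have $\|G(t,t')\|\le1$. Put $\kappa=\int\|K\|_1dt$ and
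$$I_n=\int\operatorname{Tr}\big[K(t_1)G(t_1,t_2)\cdots K(t_n)G(t_n,t_1)\big]\,dt_1\cdots dt_n .$$
Then $|I_n|\le\kappa^n$. For small $\lambda$, define
$$\Delta(\lambda)=\exp\Big(-\sum_{n\ge1}\frac{(-i\lambda)^nI_n}{n}\Big).$$

**Lemma 10.** The function $\Delta(\lambda)$ is entire, and $|\Delta(\lambda)|\le e^{\kappa|\lambda|}$. The value $\Delta:=\Delta(1)$ is continuous in $m$ for $\operatorname{Im}m\le0$ and holomorphic for $\operatorname{Im}m<0$. For real $m$, $|\Delta|^2$ equals $p_\varepsilon(m)$, or $\det(1-N_\infty^\flat)$ in the fibre.

*Proof.* First let $K$ be supported in $[t_-,t_+]$, and let $U^\lambda$ be the propagator of $D+\lambda K$. We have the Jost–Pais type identity [15]
$$\Delta(\lambda)=\det\nolimits_{\operatorname{ran}1_-}\big(1_-U_0(t_-,t_+)U^\lambda(t_+,t_-)1_-\big). \tag{5.1}$$
To prove it, write the operator on the right as $1+Z$ and expand each factor $\mathbf 1_{t>t'}-1_-$ in $I_n$. The term without $1_-$ vanishes. A term with $j$ factors $1_-$ cuts the cycle into $j$ time-ordered chains, each a term of the Dyson series of $Z$. Counting cyclic rotations replaces $1/n$ by $1/j$. The exponent in $\Delta$ becomes $-\sum_j(-1)^j\operatorname{Tr}Z^j/j$, which proves (5.1).

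For the bound, pass to the interaction picture of $\operatorname{Re}D$, so that $-iD=-\tau_3\gamma$. Let $\gamma_\pm$ be the blocks of $\gamma$. Let $\Phi(t)$ be the restriction of $U^\lambda(t,t_-)U_0(t_-,t)$ to $\operatorname{ran}1_-$. It differs from the inclusion by a trace class operator, and
$$\dot\Phi=-(\tau_3\gamma+i\lambda K)\Phi-\Phi\gamma_- .$$
Let $R=\Phi(\Phi^*\Phi)^{-1/2}$, an isometry with components $R_\pm$. Then
$$\tfrac12\frac d{dt}\log\det(\Phi^*\Phi)=\operatorname{Im}\operatorname{Tr}(\lambda R^*KR)-\operatorname{Tr}(R_+^*\gamma_+R_+)-\operatorname{Tr}\big(\gamma_-(1-R_-R_-^*)\big).$$
The right side is at most $|\lambda|\|K\|_1$. Since $|\Delta(\lambda)|^2\le\det(\Phi^*\Phi)(t_+)$, the bound follows.

In the fibre, truncate $K$ in time. The coefficients $I_n$ converge, so Vitali's theorem applies. The $I_n$ are continuous in $m$, and holomorphic for $\operatorname{Im}m<0$, by dominated convergence. Vitali's theorem passes these properties to $\Delta$. The last assertion follows from (5.1) and unitarity, with a trace norm limit in the fibre. ∎

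Define
$$\mathcal L_\varepsilon(m)=\varepsilon^4\log|\Delta|^2,\qquad \mathcal L_F(m)=\frac{ab}{4\pi^2}\log|\Delta^\flat|^2,\qquad\mathcal L(m)=\int\mathcal L_{F(z)}(m)\,dz .$$
By (2.3) and (3.3), these functions are bounded above, uniformly in $\varepsilon$ and $z$ and locally uniformly in $m$. For real $m$, Proposition 7 gives $\mathcal L_F=-w(F,m)$.

### 5.2 Localising the determinant

Now let $\operatorname{Im}m<0$. A solution of $i\dot u=Du$ in $\operatorname{ran}1_\pm$ satisfies $\frac d{dt}\|u\|^2=\mp2\langle u,\gamma u\rangle$. Hence, for $L>0$,
$$2c_m\int_{|t-t'|>L}\|\Lambda^{-1/2}G(t,t')v\|^2dt\le\sum_\pm\|G(t'\pm L,t')v\|^2\le\|v\|^2 . \tag{5.2}$$
The same holds with $G(t',t)^*$ in place of $G(t,t')$. The energy identity with a source shows that $\mathcal G=\Lambda^{-1/2}G\Lambda^{-1/2}$ has norm at most $1/c_m$ on $L^2(\mathbb R;\mathfrak h)$.

The Birman–Schwinger operator is
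$$T=i\Lambda^{1/2}KG\Lambda^{-1/2}=i(\Lambda^{1/2}K\Lambda^{1/2})\,\mathcal G .$$
It is Hilbert–Schmidt by (2.3) and (5.2), and so is $T^\flat$. We have $\operatorname{Tr}T^n=i^nI_n$ for $n\geq2$, so
$$\Delta=e^{iI_1}\det\nolimits_2(1+T).$$
Put $\ell(\lambda)=\lambda-\log(1+\lambda)\in[0,\infty]$ and $\Sigma=T+T^*+TT^*$. The product formula for $\det_2$ [16] gives
$$\log|\Delta|^2=-2\operatorname{Im}I_1+\|T\|_2^2-\operatorname{Tr}\ell(\Sigma). \tag{5.3}$$

**Lemma 11.** If $E\cdot B\ne0$, then $\mathcal L_F$ is harmonic for $\operatorname{Im}m<0$ and continuous up to the real axis.

*Proof.* We must show that $\Delta^\flat\ne0$. For real $m$ this follows from Proposition 7.

Otherwise, suppose $\Delta^\flat=0$. Then $f=-T^\flat f$ for some $f\ne0$. The function $u=G\Lambda^{-1/2}f$ is nonzero, solves $i\dot u=(D+K)u$, and has $\Lambda^{-1/2}u\in L^2$. So $Wu$ contradicts Lemma 8. ∎

**Lemma 12.** In the frame at $z$, let $v_\varepsilon\to v$ in $\mathfrak h$. For fixed $t'$, the functions $\Lambda^{-1/2}G(\cdot,t')v_\varepsilon$ and $\Lambda^{-1/2}G(t',\cdot)^*v_\varepsilon$ converge in $L^2(\mathbb R;\mathfrak h)$ to their constant-field counterparts. Consequently, $T$ and $T^*$ converge strongly.

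*Proof.* Lemma 6 gives convergence on bounded time intervals. By (5.2), the tails are uniformly small provided that, in the constant field, $u(t)=G(t,t')v\to0$ as $|t|\to\infty$. We may assume $v\in\bigcap_rH^r$, and we consider $t\to+\infty$.

By Lemma 4(b), $[\Lambda,D]=[\Lambda,\Gamma]$ is bounded. Using $\gamma\ge0$ and $\partial_t\Lambda^2\in\mathcal O^1$, we obtain
$$\frac d{dt}\|\Lambda u\|^2\le C\|\Lambda u\|\|u\| .$$
So $\|\Lambda u\|\le C\langle t\rangle$, and
$$\langle u,\Lambda^{-1}u\rangle\ge\frac{\|u\|^3}{\|\Lambda u\|}\ge\frac{c\|u\|^3}{\langle t\rangle}.$$
The left side is integrable and $\|u\|$ is decreasing, so $u\to0$. The other time direction and the adjoint are treated in the same way.

Integrating over $t'$ gives convergence of $\mathcal G$ and $\mathcal G^*$ on compactly supported continuous functions. Uniform boundedness and Lemma 6 give the last statement. ∎

**Proposition 13.** We have $\limsup\mathcal L_\varepsilon(m)\le\mathcal L(m)$ whenever $\operatorname{Im}m<0$. There is $m_0\in\mathcal S$ with $\operatorname{Im}m_0<0$ such that $\mathcal L_\varepsilon(m_0)\to\mathcal L(m_0)>-\infty$.

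*Proof.* We treat the three terms of (5.3). By (2.1), evaluating each integrand in the frame at $z$,
$$\varepsilon^4I_1=-\int dz\int dg\,\langle K(0)^*g,1_-g\rangle,$$
$$\varepsilon^4\|T\|_2^2=\int dz\int dg\int dt\,\|\Lambda(t)^{-1/2}G(0,t)^*K(0)^*\Lambda(0)^{1/2}g\|^2 .$$
Use (2.2) and (5.2) for domination, Lemmas 6 and 12 for convergence, and (3.1) to identify the limits. These are
$$\int\frac{ab}{4\pi^2}I_1^\flat\,dz\qquad\text{and}\qquad\int\frac{ab}{4\pi^2}\|T^\flat\|_2^2\,dz .$$

For a positive operator $Z$ on $L^2(\mathbb R;\mathfrak h)$ we have $\varepsilon^4\operatorname{Tr}Z=\int\operatorname{Tr}(\tilde\chi Z\tilde\chi)\,dz$, again in the frame at $z$. Suppose $Z$ converges strongly in each frame to a covariant operator. Then Fatou's lemma and (3.2) give
$$\liminf\varepsilon^4\operatorname{Tr}Z\ge\int\frac{ab}{4\pi^2}\operatorname{Tr}Z^\flat\,dz . \tag{5.4}$$
Apply this to $Z=\min(\ell,n)(\Sigma)$ and let $n\to\infty$. This proves the first assertion.

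By Proposition 5(2), $\|T\|\le C|m|^{1/2}/c_m$, with $C$ independent of $m$. Choose $m_0$ with argument $-\pi/16$ and modulus so large that $\|T\|\le\frac14$. Then
$$Z=C'(TT^*+T^*T)-\ell(\Sigma)\ge0$$
for an absolute constant $C'$. Apply (5.4) to this operator and use the convergence of $\varepsilon^4\|T\|_2^2$. This gives the reverse inequality for $\varepsilon^4\operatorname{Tr}\ell(\Sigma)$ and shows that its limit is finite. ∎

### 5.3 Return to real masses

Choose $m_*<\min I$. Let $\mathcal D\subset\{\operatorname{Im}m<0\}$ be a bounded smooth Jordan domain with $\overline{\mathcal D}\subset\mathcal S$, $m_0\in\mathcal D$ and $I\subset\partial\mathcal D$. Let $\nu$ be its harmonic measure at $m_0$.

The function $\mathcal L_\varepsilon$ is subharmonic by Lemma 10, and each $\mathcal L_{F(z)}$ is harmonic by Lemma 11. Tonelli's theorem applies because of the uniform upper bounds, so
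$$\mathcal L_\varepsilon(m_0)\le\int\mathcal L_\varepsilon\,d\nu,\qquad\mathcal L(m_0)=\int\mathcal L\,d\nu .$$
By Proposition 13, $\mathcal L\in L^1(\nu)$ and
$$\liminf\int(\mathcal L_\varepsilon-\mathcal L)\,d\nu\ge0 .$$

On the other hand, (4.6) and Proposition 13 give $(\mathcal L_\varepsilon-\mathcal L)_+\to0$ almost everywhere on $\partial\mathcal D$. This function is dominated by $C-\mathcal L$, so its integral tends to zero. Together these facts give
$$\int|\mathcal L_\varepsilon-\mathcal L|\,d\nu\to0 .$$
The density of $\nu$ is bounded below on $I$, where $\mathcal L_\varepsilon=\varepsilon^4\log p_\varepsilon$ and $\mathcal L=-\mathcal W$. With (4.6), this proves Theorem 2. ∎

## 6. Proof of Theorem 3

The field vanishes outside $\Omega$. For fixed $z\in\Omega$, the fields of finitely many $\mathcal A_j$ span $\mathbb R^6$ at $z$. Given the other coefficients, $(E\cdot B)(z)$ is a nonzero polynomial in the corresponding $\xi_j$. So it is almost surely nonzero.

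By Fubini's theorem and second countability, it remains to prove a local statement: near any $(z_0,\xi^0)$ with $E\cdot B\neq0$, the returning pairs $(z,\xi)$ form a null set.

*Rays ending at $z_0$.* Put $e=\pm|p|$, $v=p/e\in S^2$ and $d\tau=ds/e$. Then (1.1) becomes the smooth system
$$z'=e(1,v),\qquad e'=e\,E\cdot v,\qquad v'=E+v\times B-(E\cdot v)v .$$
At $e=0$, the last equation is the projectivised Lorentz flow. It has a sink $v_+$ and a source $v_-$, with $E\cdot v_\pm=\pm a$, and every other orbit runs from $v_-$ to $v_+$. The equilibria $(z,0,v_\pm(z))$ form normally hyperbolic manifolds. The normal eigenvalues are $\pm a$, in the direction $e$, and a pair with real part $\mp a$.

Along a ray ending at $z_0$ we have $|e|\le C|s-s_0|$, so $|\tau|\to\infty$. The equation for $v$ is asymptotically autonomous, so $v$ tends to $v_+$ or $v_-$. Since $e\to0$, the limit is $v_-$ if $e>0$ and $v_+$ if $e<0$. The ray is thus a branch of the one-dimensional stable or unstable fibre of that equilibrium.

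By the invariant foliation theorem [17], exactly two rays end at $z_0$. They are $C^1$ in $z_0$ and depend continuously, in $C^1$, on the potential. In particular, not returning is an open condition in $(z,\xi)$, so the set we are estimating is measurable.

Fix one of the two rays. Choose $s_1<s_0$ so close to $s_0$ that the ray stays in $\Omega$ on $[s_1,s_0]$ and $\partial y(s_1)/\partial y_0$ is invertible. This is possible because the derivative tends to the identity as $s_1\uparrow s_0$.

*Few rays come from $p=0$.* Let $\mathcal Z\subset\mathbb R^6$ be the set of data at time $s_1$ whose backward ray reaches $p=0$. Such a ray with $|p(s_1)|>2r$ spends a time at least $cr$ in the shell $r\le|p|\le2r$, inside a fixed bounded region of spacetime. The flow preserves volume, and the shell has volume $O(r^3)$. So $\mathcal Z\cap\{|p|>2r\}$ has measure $O(r^2)$, and $\mathcal Z$ is null.

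*Perturbing the ray.* For $c\in\mathbb R^3$, add the scalar potential
$$-\eta^{-1}\rho\big((s-s_1)/\eta\big)\,\zeta(y)\,c\cdot y .$$
Here $\rho\in C_c^\infty(0,1)$ has integral one, and $\zeta$ is a cutoff with small support that equals $1$ near $y(s_1)$. As $\eta\to0$, its effect on the backward flow tends in $C^1$ to $(y,p)\mapsto(y,p-c)$. For small $\eta$, the map $(y_0,c)\mapsto(y,p)(s_1)$ therefore has invertible derivative at $c=0$.

This remains true if the three perturbations are replaced by nearby members $\mathcal A_i,\mathcal A_j,\mathcal A_k$ of our sequence, supported in $s_1<s<s_1+\eta$. Hence
$$(y_0,\xi_i,\xi_j,\xi_k)\mapsto(y,p)(s_1)$$
is a local diffeomorphism throughout a neighbourhood of $(z_0,\xi^0)$.

The set $\mathcal Z$ depends only on the field before $s_1$, so it does not depend on these six variables. Its preimage is therefore null. Fubini's theorem, applied to each of the two rays, completes the proof. ∎
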